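\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\ee}{\mathsf{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Infinitely many conformal Willmore tori in generic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\sc abstract.} We prove that on every closed three-manifold an open and dense set of Riemannian metrics admits infinitely many smooth immersed tori which are critical for the conformal Willmore functional. There is no constraint, there are no branch points, and the metric need not be close to a model geometry. The tori come from a Lyapunov--Schmidt reduction on Hopf tori of increasing length. They accumulate at a critical point of the eigenvalue ratio of the Cotton--York tensor, and such a point exists for a topological reason.

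\medskip
\centerline{{\bf AMS subject classification:} 53C42, 53C18, 58E30, 35J30.}

\section{Introduction}

Let $\Sigma$ be a closed surface immersed in a Riemannian three-manifold $(M,g)$, and let $A^\circ$ be its trace-free second fundamental form. The \emph{conformal Willmore functional}
$$I(\Sigma;g)=\frac12\int_\Sigma|A^\circ|^2\,d\Sigma$$
depends only on the conformal class of $g$. Its critical points are called \emph{conformal Willmore surfaces}. The basic question is whether a three-manifold without symmetries contains any, and if so how many. Minimization does not answer it directly: small spheres have almost zero energy, $I$ does not in general control the area, and minimizing sequences can develop branch points.

Mondino \cite{Mon} approached the question by a finite dimensional reduction on round spheres, for metrics close to the Euclidean one. Carlotto and Mondino \cite{CM} treated metrics close to the round metric of $S^3$. Other examples rely on symmetries of the ambient space; see for instance \cite{Ro}. In general manifolds, the variational results of \cite{KMS,MR,CL} change the functional, constrain the area, or assume a Douglas type condition. The small spheres of Lamm and Metzger \cite{LM} and the small tori of Ikoma, Malchiodi and Mondino \cite{IMM1,IMM2} are critical for $\int H^2$ under an area constraint. To our knowledge, the literature does not provide even one smooth closed conformal Willmore surface for a generic metric on a closed three-manifold.

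We show that there are infinitely many. This is a counterpart of the theorem of Irie, Marques and Neves \cite{IMN}, by which generic metrics admit infinitely many closed minimal surfaces.

\begin{thm}\label{main}
Let $M$ be a closed three-manifold. For every $g$ in an open and dense subset of the space of $C^\infty$ Riemannian metrics, $(M,g)$ contains infinitely many smooth immersed conformal Willmore tori with pairwise distinct images.
\end{thm}

The set of metrics is explicit. Fix a local orientation, let $P=\mathrm{Ric}-\frac14Rg$, and let
$$Y_{ij}=\varepsilon_{ikl}\nabla_kP_{lj}$$
be the \emph{Cotton--York tensor}. It is symmetric, trace-free and divergence-free, and $Y(e^{2u}g)=e^{-u}Y(g)$. Where $Y\neq0$, the metric $\hat g=|Y|^{2/3}g$ depends only on the conformal class, and its Cotton--York tensor has norm one. If $\lambda_1\le\lambda_2\le\lambda_3$ are the eigenvalues of $Y$, the \emph{eigenvalue ratio}
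$$r=\frac{\lambda_2-\lambda_1}{\lambda_3-\lambda_1}\in[0,1]$$
is conformally invariant. Reversing the orientation replaces $r$ by $1-r$. Where $0<r<1$, let $E_1,E_2,E_3$ be a local $\hat g$-orthonormal frame of eigenvectors.

\begin{df}
A point $p\in M$ is \emph{admissible} if
\begin{itemize}
\item[(i)] the eigenvalues of $Y(p)$ are distinct;
\item[(ii)] $p$ is a nondegenerate critical point of $r$;
\item[(iii)] $\hat g(\hat\nabla_{E_2}E_2,E_1)$ and $\hat g(\hat\nabla_{E_2}E_2,E_3)$ do not vanish at $p$.
\end{itemize}
\end{df}

On a closed manifold, the metrics with an admissible point form an open and dense set (Proposition \ref{generic}). So Theorem \ref{main} follows from a local result, in which $M$ need not be compact.

\begin{thm}\label{local}
Let $p$ be an admissible point of a smooth Riemannian three-manifold $(M,g)$. For infinitely many primes $N$ there is a smooth immersed conformal Willmore torus in $(M,g)$ which has diameter $O(N^{-3/2})$, lies at distance $O(N^{-7/8})$ from $p$, and has energy comparable to $N$.
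\end{thm}

\begin{rem}
\begin{enumerate}
\item The tori have self-intersections. We do not obtain embedded surfaces, and we do not decide whether Theorem \ref{main} holds for all metrics.
\item In \cite{Mon} small scales are described by the traceless Ricci tensor, which is not conformally covariant. The non-existence statement \cite[Theorem 1.3]{Mon} cannot hold as written: for a conformally flat metric of non-constant curvature, small Euclidean spheres are totally umbilic and are small perturbations of geodesic spheres. This is why the Cotton--York tensor appears here. We use the general method of \cite{Mon}, but none of its results.
\end{enumerate}
\end{rem}

Let us describe the idea informally. Shrink a Willmore surface of $\R^3$ by a factor $\rho$ and place it in $M$. Its energy changes by $\rho^3\langle\T,Y\rangle+O(\rho^4)$, where $\T$ is a tensor attached to the surface. An area constraint would fix $\rho$. Without one, the terms of order $\rho^3$ and $\rho^4$ must balance. Then $\langle\T,Y\rangle$ has to be nearly zero at a point where it is nearly critical in all other parameters, which is one equation too many.

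We find the missing parameter in an infinite family of surfaces, Pinkall's Hopf tori \cite{Pin}. We project them stereographically from a point very close to a double curve. Then $\T$ is computed from the two crossing sheets alone, and their angle can be matched with $r(p)$. A torus made of $N$ periods achieves this up to an error of order $N^{-3/2}$, while the inverse of its Jacobi operator has norm $O(N)$. The gap between these two rates allows us to solve the equation exactly.

The paper is organized as follows. Section \ref{s:cotton} concerns the Cotton--York tensor and proves that admissible points exist generically. Section \ref{s:hopf} studies Hopf tori in $S^3$: their geometry, their second variation, and their response to a change of metric. In Section \ref{s:M} we transplant them into $M$, perform the reduction, and prove the theorems.

\begin{center}{\bf Notations and conventions}\end{center}

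\noindent 1) For vectors $X,Z$ we write $X^2=X\otimes X$ and $X\odot Z=X\otimes Z+Z\otimes X$. Symmetric tensors are identified with matrices in orthonormal frames. The Euclidean metric is $\delta$, and $g_0$ is the metric of the unit sphere $S^3$.

\noindent 2) Surfaces are immersed, and their subsets are taken in the domain of the immersion. With a unit normal $\nu$ we put $A(X,Z)=\langle\nabla_XZ,\nu\rangle$, $H=\mathrm{tr}A$, and
$$T(X,Z)=A^\circ(\nu\times X,Z).$$
The tangential tensor $T$ is symmetric and trace-free. It does not depend on the choice of $\nu$. Like $Y$, it changes sign with the ambient orientation; we call such objects \emph{pseudo-tensors}.

\noindent 3) The letter $C$ denotes positive constants independent of $N$, and $x\asymp y$ means $C^{-1}y\le x\le Cy$.

\section{Preliminary results: the Cotton--York tensor}\label{s:cotton}

Let $\Y$ be the linearization of $Y$ at $\delta$. It is a homogeneous third order operator with constant coefficients. The following result is due to Gasqui and Goldschmidt \cite{GG} and Beig \cite[Section 3]{Be}.

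\begin{thm}\label{exact}
A smooth symmetric tensor field $k$ on $\R^3$ satisfies $\Y k=0$ if and only if $k=L_X\delta+\phi\delta$ for a vector field $X$ and a function $\phi$. Every trace-free, divergence-free symmetric field on $\R^3$ has the form $\Y k$.
\end{thm}

Let $\Pol_d$ be the space of symmetric tensor fields whose entries are homogeneous polynomials of degree $d$. Taking Taylor expansions, we see that $\Y\Pol_d$ consists of all trace-free, divergence-free elements of $\Pol_{d-3}$. For a positive orthonormal frame $\zeta$ of $(M,g)$, let $Y_\zeta$ be the matrix of $Y$ in that frame, and let $D_\zeta=(D_{ijl})$, where $D_{ijl}=\nabla_iY_{jl}$.

\begin{lem}\label{charts}
There are charts $\phi_\zeta$, depending smoothly on $\zeta$, with $d\phi_\zeta(0)=\zeta$ and $\phi_{\zeta R}=\phi_\zeta\circ R$ for $R\in SO(3)$, such that $\phi_\zeta^*g$ is conformal to $\delta+k_\zeta$ and
$$k_\zeta=k_\zeta^{(3)}+k_\zeta^{(4)}+O(|x|^5),\qquad k^{(d)}_\zeta\in\Pol_d,\qquad \Y k_\zeta^{(3)}=Y_\zeta,\qquad (\Y k_\zeta^{(4)})_{jl}=x_iD_{ijl}.$$
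\end{lem}

\begin{proof}
Let $p'$ be the base point of $\zeta$ and put $u(\exp_{p'}v)=\frac12P_{p'}(v,v)$. The metric $e^{2u}g$ has zero curvature at $p'$, and its Cotton--York tensor has the same $1$-jet there as that of $g$. Take its normal coordinates. Then $k_\zeta=O(|x|^3)$, and so $Y(\delta+k_\zeta)=\Y k_\zeta+O(|x|^3)$.
\end{proof}

The next proof uses the fact that the two kinds of line defects of a biaxial tensor field do not commute. This is familiar from the theory of liquid crystals \cite{PT}.

\begin{pro}\label{generic}
On a closed three-manifold, the metrics with an admissible point form a set which is open in the $C^5$ topology and dense in the $C^\infty$ topology.
\end{pro}

\begin{proof}
Openness follows from the implicit function theorem. For density we may assume that $M$ is connected.

\emph{Step 1: a critical point with distinct eigenvalues.} By Theorem \ref{exact}, the map which sends the $3$-jet of a metric to $Y$ is a submersion onto the five-dimensional space of trace-free symmetric matrices. The matrices with exactly two equal eigenvalues form a submanifold of codimension two. By Thom's transversality theorem, after a small perturbation $Y$ has no zeros and is transverse to this submanifold.

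We claim that $r$ then has a critical point in $U=\{0<r<1\}$. Passing to a double cover, we assume that $M$ is oriented. The sets $\Gamma_0=\{r=0\}$ and $\Gamma_1=\{r=1\}$ are closed one-dimensional submanifolds, so $U$ is connected. Suppose that the claim is false. Then $r$ attains neither its minimum nor its maximum in $U$, so $\Gamma_0$ and $\Gamma_1$ are non-empty. Moreover $r:U\to(0,1)$ is a proper submersion, hence a trivial bundle with connected fibre. For small $t>0$, the set $\{0<r<t\}$ is therefore connected and carries $\pi_1(U)$. It lies in a punctured tubular neighbourhood of one component of $\Gamma_0$, whose fundamental group is $\Z^2$. Hence $\pi_1(U)$ is abelian.

On the other hand $M$ is parallelizable, so the ordered eigenlines define a map $U\to SO(3)/(\Z_2\times\Z_2)$. The fundamental group of the target is the quaternion group $Q_8$. By transversality, a meridian of $\Gamma_0$ reverses $E_1,E_2$ and preserves $E_3$, while a meridian of $\Gamma_1$ reverses $E_2,E_3$ and preserves $E_1$. Their images in $Q_8/\{\pm1\}$ are distinct and non-trivial. So their images in $Q_8$ do not commute, a contradiction.

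\emph{Step 2: the remaining conditions.} Let $p$ be the critical point just found. Near $p$ we work with $\hat g$, in normal coordinates along $E_1,E_2,E_3$. All eigenvalues of $Y$ are then critical at $p$, and
\begin{equation}\label{Dvanish}
D_{ijj}=0\ \text{ for all $i,j$ (no summation)},\qquad D_{22j}=(\lambda_2-\lambda_j)\,\hat g(\hat\nabla_{E_2}E_2,E_j).
\end{equation}
Add to $\hat g$ a small multiple of a cut-off of $k\in\Pol_4$, where
$$\Y k=x_2\,e_2\odot(e_1+e_3)-(x_1+x_3)\,e_1\odot e_3.$$
This leaves the $1$-jets of the eigenvalues at $p$ unchanged and moves $D_{221}$ and $D_{223}$. So we can arrange (iii).

Finally, if $B$ is a trace-free symmetric matrix with $Bv=0$, then $\langle v,x\rangle^2B\in\Y\Pol_5$. Regard $r$ as a function of a trace-free matrix. Its gradient at $Y(p)$ is non-zero, so for $v$ in a non-empty open set there is such a $B$ with $dr(B)=1$. Using three independent vectors $v$, we can add any small multiple of a positive definite form to the Hessian of $r$ at $p$, without changing the $4$-jet of the metric there. This gives (ii).
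\end{proof}

\section{The conformal Willmore functional on Hopf tori of $S^3$}\label{s:hopf}

\subsection{Geometric quantities}

The material of this subsection goes back to Pinkall \cite{Pin} and to Langer and Singer \cite{LS}. Regard $S^3$ as the unit quaternions and let $f(x)=xi$ be the Hopf field. The Hopf map $\pi$ is a Riemannian submersion onto a sphere of radius $1/2$. Orient $S^3$ so that $\nabla_Xf=f\times X$.

Let $\Gamma(s)$ be a horizontal curve of unit speed and let $\gamma=\pi\circ\Gamma$. The cylinder $\Gamma(s)e^{it}$ has the flat metric $ds^2+dt^2$. Put $\tau=\partial_s$ and $\nu=\tau\times f$, and let $2\kappa$ be the geodesic curvature of $\gamma$. Then $A=2\kappa\tau^2-f\odot\tau$, and hence
\begin{equation}\label{Thopf}
T=f^2-\tau^2-\kappa\,f\odot\tau,\qquad \dv T=-\kappa'f.
\end{equation}
The cylinder is a Willmore surface if and only if
$$\kappa''+2\kappa(1+\kappa^2)=0.$$
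For $|a|<1$ take the solution with $\kappa(0)=a$ and $\kappa'(0)=0$. It has mean zero and satisfies $\kappa'^2+(1+\kappa^2)^2=(1+a^2)^2$. Its period $\ell(a)=\sqrt2\pi(1-\frac38a^2+O(a^4))$ is analytic on $(-1,1)$.

Let $\mathbf x,\mathbf t,\mathbf n$ be the unit position, tangent and normal vectors of $\gamma$. The Frenet equations show that $2\kappa\,\mathbf x+\kappa'\,\mathbf t+(1-\kappa^2)\,\mathbf n$ is a constant vector of length $1+a^2$. We take its direction as the north pole. The sine of the latitude of $\gamma$ is then $2\kappa/(1+a^2)$. The curve always moves eastwards, and its angle $\theta$ with the east direction satisfies
\begin{equation}\label{atheta}
\tan\theta=\frac{\kappa'}{1-\kappa^2},\qquad (1+a^2)^2=\frac{(1-\kappa^2)^2}{\cos^2\theta}+4\kappa^2.
\end{equation}
During one period the longitude increases by $2\pi\omega(a)$, where
$$\omega(a)=\frac1\pi\int_0^{\ell}\frac{(1+a^2)(1-\kappa^2)}{(1+a^2)^2-4\kappa^2}\,ds=\sqrt2\Big(1+\frac{a^2}8+O(a^4)\Big).$$
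In particular $\omega$ is analytic and non-constant.

We have $\Gamma^{-1}\Gamma'=je^{i\alpha}$ with $\alpha'=\pm2\kappa$, and this is $\ell$-periodic. So the shift $s\mapsto s+\ell$ is realized by a left multiplication, which covers the rotation by $2\pi\omega$. If $\omega(a)=n/N$ in lowest terms, then $\Gamma(s+N\ell)=\pm\Gamma(s)$. In this case the cylinder closes up to a Willmore torus, made of the $N$ congruent cells $Q_i=\{i\ell\le s\le(i+1)\ell\}$. The curve $\gamma$ is then invariant under the rotation by $2\pi/N$.

\begin{lem}\label{nine}
If $a\ne0$, the only conformal Killing fields of $S^3$ tangent to the cylinder along a strip $s_1<s<s_2$ are the multiples of $f$.
\end{lem}

\begin{proof}
The conformal Killing fields split according to their frequency $0,1,2$ under the Hopf action, and we may treat each frequency separately. Frequency $0$ consists of $f$ and the lifts of the rotations of the base. A non-zero rotation field is not tangent to $\gamma$, because $\kappa$ is not constant. Frequency $1$ consists of the gradients of the functions $\langle x,v\rangle$. If $\langle\nu,v\rangle\equiv0$, then $A$ annihilates the tangential part of $v$; since $\det A=-1$, this forces $v=0$. Frequency $2$ is spanned by the horizontal fields $xj$ and $xk$, which turn relative to $\tau$ along each fibre.
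\end{proof}

The normal components of the conformal Killing fields thus form a nine-dimensional space $\mathcal K$.

\subsection{The second variation}

Let $L$ be the second variation operator of $I$ on the cylinder. It is self-adjoint with principal part $\frac12\Delta^2$. Its coefficients are independent of $t$, $\ell$-periodic in $s$, and analytic in $a$. For $a=0$ the cylinder covers the Clifford torus and $L=\frac12(\Delta+2)(\Delta+4)$; see \cite{Wei}. On a torus with $N$ cells we use the norms
$$\|u\|_+=\max_i\|u\|_{W^{2,20/9}(Q_i)},\qquad \|\varphi\|_-=\max_i\|\varphi\|_{W^{2,20/11}(Q_i)},\qquad \|\Lambda\|_*=\sup_{\|\varphi\|_-\le1}\Lambda(\varphi).$$
The two exponents are conjugate. By a partition of unity, $\|\Lambda\|_*$ is comparable to the sum over the cells of the local $W^{-2,20/9}$ norms of $\Lambda$.

\begin{pro}\label{linear}
Let $0<a_*<1$. There are an interval $\mathcal A=(a_*,a_{**})$, on which $\omega'\neq0$ and $2\omega\notin\Z$, and real analytic functions $\vartheta_1,\dots,\vartheta_J$ on $\omega(\mathcal A)$, with the following properties.
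\begin{itemize}
\item[(a)] Each $\vartheta_l$ either has nowhere vanishing second derivative, or is affine with at least one irrational coefficient.
\item[(b)] Let $a$ range in a compact subset of $\mathcal A$, let $\omega(a)=n/N$ in lowest terms, and suppose that for a fixed $\delta_0>0$
\begin{equation}\label{gap}
\dist\big(N\vartheta_l(n/N),\Z\big)\ge\delta_0/N,\qquad l=1,\dots,J.
\end{equation}
Then $\ker L=\mathcal K$ on the torus. If $\Lambda$ annihilates $\mathcal K$, then $Lu=\Lambda$ has a solution with $\|u\|_+\le CN\|\Lambda\|_*$.
\end{itemize}
\end{pro}

\begin{proof}
Decompose functions into the modes $e^{ijt}v(s)$, $j\in\Z$. By G\aa rding's inequality there is $j_0$ such that $L$ is $H^2$-coercive on the modes $|j|>j_0$, uniformly in $a$ and $N$. For $|j|\le j_0$ we have a fourth order ordinary differential equation. Its monodromy $M_j(a)$ over one period is a $4\times4$ matrix, analytic on $(-1,1)$. We call its eigenvalues multipliers. They are convergent Puiseux series in $a-a_*$. We shrink $\mathcal A$ several times, using that a non-zero Puiseux series has no zeros on a small interval $(a_*,a_{**})$.

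\emph{Step 1: the multipliers.} For $j=0$, the rotations of the base give three solutions, with multipliers $1$ and $e^{\pm2\pi i\omega}$. Let $v_0$ be the first of them. Differentiating the family of curves in $a$ gives a solution with $v(s+\ell)=v(s)+2\pi\omega'(a)v_0(s)$. So the multiplier $1$ has a Jordan block of size two.

Let $j\neq0$. At $a=0$ the multipliers are $e^{i\sqrt2\pi\xi}$ with $\xi^2\in\{2-j^2,4-j^2\}$. They are simple, except for a Jordan block with multiplier $1$ when $|j|=2$. For $|j|=2$ the number $1$ is a multiplier for every $a$, because the fields $xj$ and $xk$ are left-invariant. Consider the characteristic polynomial, divided by $\mu-1$ if $|j|=2$. Its discriminant is non-zero at $a=0$, hence on $\mathcal A$. So on $\mathcal A$ all multipliers are simple, except that $1$ may be double when $|j|=2$.

Call the six functions $\pm1$, $\pm e^{\pm i\pi\omega(a)}$ \emph{trivial}. We may assume that each multiplier is either identically trivial or nowhere trivial on $\mathcal A$, and that it has modulus one either everywhere or nowhere. For trivial $\mu$, the minors of $M_j-\mu$ are analytic on $(-1,1)$. So on $\mathcal A$ the nullity of $M_j-\mu$ is at most its value at $a=0$. The eigenspaces of the trivial multipliers therefore have total dimension at most $2$ if $|j|=1$, at most $1$ if $|j|=2$, and $0$ if $|j|>2$. In particular, a double multiplier has a Jordan block.

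For each non-trivial multiplier $\mu$ of modulus one with $j\ne0$, write $\mu^2=e^{2\pi i\vartheta(\omega)}$. These are the functions $\vartheta_l$. We may assume that $\vartheta''$ vanishes identically or nowhere. Suppose that $\vartheta=\alpha\omega+\beta$ with $\alpha,\beta$ rational. The analytic function $\det(M_j^2-e^{2\pi i(\alpha\omega+\beta)})$ then vanishes on $\mathcal A$, hence at $a=0$. Therefore
$$\alpha\sqrt2+\beta\in\{0,\pm\sqrt2,\pm\sqrt6\}+\Z.$$
This forces $\alpha\in\{0,\pm1\}$ and $\beta\in\Z$, so $\mu$ is trivial. The contradiction proves (a).

\emph{Step 2: the kernel.} On the torus the boundary condition is $v(s+N\ell)=\varsigma v(s)$, where $\varsigma=\pm1$ and $\varsigma=1$ for even $j$. By \eqref{gap}, the multipliers that define the $\vartheta_l$ satisfy $|\mu^N-\varsigma|\ge2\delta_0/N$. The other multipliers of modulus one satisfy $\mu^N=\pm1$. By Step 1, $\dim\ker L\le3+2\cdot2+2\cdot1=9$. So $\ker L=\mathcal K$.

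\emph{Step 3: the estimate.} A solution exists by the Fredholm alternative. The part with $|j|>j_0$ is bounded in $H^2$ by $C\|\Lambda\|_{H^{-2}}\le C\|\Lambda\|_*$.

In a mode $|j|\le j_0$, the right-hand side is a sum of distributions supported in intervals of length $2\ell$, whose $H^{-2}$ norms add up to at most $C\|\Lambda\|_*$. Subtracting cut-offs of local solutions, we may replace it by a function of $L^1$ norm at most $C\|\Lambda\|_*$. The Cauchy data $V_i$ at $s=i\ell$ then satisfy
$$V_{i+1}=M_jV_i+B_i,\qquad V_N=\varsigma V_0,\qquad \textstyle\sum_i|B_i|\le C\|\Lambda\|_*.$$
We project onto the generalized eigenspaces of $M_j$; the projections are uniformly bounded.
\begin{itemize}
\item If $|\mu|\neq1$, then $|V_i|\le C\|\Lambda\|_*$.
\item If $\mu$ is simple, $|\mu|=1$ and $\mu^N\neq\varsigma$, then $|V_i|\le C(1+|\mu^N-\varsigma|^{-1})\|\Lambda\|_*\le CN\|\Lambda\|_*$.
\item If $\mu$ is simple and $\mu^N=\varsigma$, subtract an element of the kernel to get $V_0=0$. Then $|V_i|\le C\|\Lambda\|_*$.
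\item In a Jordan block the system is $x_{i+1}=x_i+y_i+B_i'$, $y_{i+1}=y_i+B_i''$. Periodicity gives $|\sum y_i|\le C\|\Lambda\|_*$, so $|y_i|\le C\|\Lambda\|_*$. Normalizing $x_0=0$, we get $|x_i|\le CN\|\Lambda\|_*$.
\end{itemize}
Thus $\max_i\|u\|_{L^2(Q_i)}\le CN\|\Lambda\|_*$. Interior $L^p$ estimates finish the proof.
\end{proof}

\subsection{The first variation with respect to the metric}

For $q\in S^3$ consider the stereographic projection
$$\Pi_q:S^3\setminus\{q\}\to T_qS^3,\qquad \Pi_q(x)=\frac{x-\langle x,q\rangle q}{|x-q|^2}.$$
For a symmetric tensor field $k$ on $T_qS^3$ put $k^q=|x-q|^4\,\Pi_q^*k$. Then $\Pi_q^*(\delta+k)$ is conformal to $g_0+k^q$. If $\Sigma$ is a closed Willmore surface in $S^3$ and $q\notin\Sigma$, define
$$G_q(k)=\frac d{dt}\Big|_{t=0}I(\Sigma;g_0+tk^q)=\frac d{dt}\Big|_{t=0}I(\Pi_q\Sigma;\delta+tk).$$
Since $\Pi_q\Sigma$ is a Willmore surface, $G_q$ vanishes on the fields $L_X\delta+\phi\delta$. By Theorem \ref{exact}, $G_q(k)$ depends only on $\Y k$. In particular there is a trace-free symmetric pseudo-tensor field $\T$ on $S^3\setminus\Sigma$ with
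$$G_q(k)=\langle\T(q),\Y k\rangle\qquad\text{for }k\in\Pol_3.$$

We need the behaviour of $G_q$ when $q$ is close to $\Sigma$. The leading term is linear in $A^\circ$, like the interaction term in the connected sums of Bauer and Kuwert \cite{BK}.

Fix $r_0>0$ small in terms of $\sup|A|$. The \emph{sheets near $q$} are the components of $\Sigma\cap B_{2r_0}(q)$ that meet $B_{r_0}(q)$. Let $z_i$ be the distance from $q$ to the $i$-th sheet. A bracket $[\ \cdot\ ]_i$ means that the quantities inside are taken at the point of this sheet nearest to $q$, with $\nu$ pointing towards $q$, and are parallel transported to $q$. For a tensor $D=(D_{ijl})$ put
$$\mathcal B(D,\nu,T)=(2D_{ijl}-D_{jli})\,\nu_iT_{jl}.$$

\begin{lem}\label{sheets}
There are universal constants $c_0\ne0$, $c_1\neq0$ and $c_2$ such that
\begin{equation}\label{exp3}
\T(q)=c_0\sum_i\Big[\frac{1+c_2Hz}{z^2}\,T+\frac1z\,\nu\odot\dv T\Big]_i+O\Big(|\Sigma|+\sum_i|\log z_i|\Big),
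\end{equation}
and, for $k\in\Pol_4$ with $(\Y k)_{jl}=x_iD_{ijl}$ and $D$ bounded,
\begin{equation}\label{exp4}
G_q(k)=c_1\sum_i\Big[\frac{\mathcal B(D,\nu,T)}{z^3}\Big]_i+O\Big(|\Sigma|+\sum_iz_i^{-2}\Big).
\end{equation}
Both expansions can be differentiated in $q$, at the cost of a factor $z_i^{-1}$ in the $i$-th summand of the remainder. The implied constants depend only on bounds for $A$ and its derivatives.
\end{lem}

\begin{proof}
\emph{Step 1: the form of the expansions.} In the conformal coordinates $y=\Pi_q/|\Pi_q|^2$ centred at $q$, we have $g_0=(1+O(|y|^2))\delta$. By conformal invariance, $G_q(k)$ is the Euclidean first variation of $I$ in the direction
$$\tilde k(y)=\mathcal R\,k(y/|y|^2)\,\mathcal R,$$
where $\mathcal R$ is the reflection in $y^\perp$. For $k\in\Pol_d$, the field $\tilde k$ is homogeneous of degree $-d$. The first variation equals
\begin{equation}\label{firstvar}
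\int_\Sigma A^\circ_{jl}\Big(\nabla_j\tilde k_{l\nu}-\frac12\nabla_\nu\tilde k_{jl}\Big)+A^\circ*A*\tilde k,
\end{equation}
where $*$ denotes a universal contraction. The complement of the sheets contributes $O(|\Sigma|)$.

After a rotation, a sheet is a graph $y=(w,\phi(w)-z)$, where $\phi(w)=O(|w|^2)$ and $\phi$ depends smoothly on $q$. For $d=3$, Taylor's formula writes the integrand as $K_{-4}+K_{-3}+O(|(w,z)|^{-2})$, with $K_{-m}$ homogeneous of degree $-m$ in $(w,z)$. Here $K_{-4}$ is linear in $A^\circ(0)$. The function $K_{-3}$ is the sum of a term linear in $\nabla^3\phi(0)$ and a term quadratic in $\nabla^2\phi(0)$. Integration in $w$ gives terms of order $z^{-2}$ and $z^{-1}$, and a remainder $O(|\log z|)$ whose derivative in $q$ is $O(z^{-1})$. For $d=4$ we get in the same way a term of order $z^{-3}$, linear in $A^\circ(0)$, and a remainder $O(z^{-2})$. Replacing the Euclidean $A^\circ$, $H$, $\nabla H$ by their spherical values changes only the remainders.

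Choose $k$ as an $O(3)$-equivariant linear function of $\Y k$. The coefficients are then equivariant under the group $O(2)$ that fixes $\nu$. The tensor $\nabla^2\phi$ has weights $0$ and $2$, and $\nabla^3\phi$ has weights $1$ and $3$. The pseudo-tensor $\T$ has weights $0,1,2$, and its part of weight $0$ is odd under reflections. By the Codazzi equation, $\dv T$ is a multiple of $\nu\times\nabla H$. So the only possible terms in $\T$ are
$$c_0z^{-2}T,\qquad c'z^{-1}\,\nu\odot\dv T,\qquad c''z^{-1}HT.$$
For the same reason, the leading term for $d=4$ is $z^{-3}(\beta_1D_{ijl}+\beta_2D_{jli})\nu_iT_{jl}$. The constants are universal, so we may study them by letting $q$ tend to a simple point of a Hopf torus.

\emph{Step 2: $c_0\neq0$.} Take $k=x_3^3A^\circ(0)$. On the plane $y_3=-z$, the average of $\langle A^\circ,\mathcal RA^\circ\mathcal R\rangle$ over a circle $|w|=\text{const}$ is $|A^\circ|^2z^4|y|^{-4}$. Hence
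$$\int_{\{y_3=-z\}}\langle A^\circ(0),\tilde k\rangle\,dw=-\frac{\pi}{4z}|A^\circ(0)|^2.$$
The tangential derivatives in \eqref{firstvar} integrate to zero on this plane. So the leading term of $G_q(k)$ is half the $z$-derivative of the last expression, which is not zero.

\emph{Step 3: the other constants.} Moving $q$ along a geodesic with velocity $v$ amounts to moving $\Pi_q\Sigma$ by a conformal Killing field. Up to a sign and a translation, this field is $X=|x|^2v-2\langle v,x\rangle x$. Let $k\in\Pol_3$ and $B=\Y k$. The translation contributes nothing, because $G_q$ vanishes on $\Pol_2$. Hence
\begin{equation}\label{deriv}
\langle\nabla_v\T,B\rangle=\pm G_q(k_v),\qquad k_v=L_Xk-\tfrac23(\dv X)k\in\Pol_4.
\end{equation}
The conformal covariance of $Y$ gives
\begin{equation}\label{Ykv}
\Y k_v=L_XB+\tfrac13(\dv X)B=2\,x\odot Bv-2\,v\odot Bx-6\langle v,x\rangle B.
\end{equation}
By \eqref{deriv}, for every vector $Z$ we have $\langle\dv\T,Z\rangle=G_q(k')$, where $\Y k'\in\Y\Pol_4$ depends linearly and $SO(3)$-equivariantly on $Z$. But $\Y\Pol_4$ is the sum of the irreducible representations of dimensions $5$ and $7$. So $\Y k'=0$, and $\dv\T=0$. By Step 1, the tangential part of $\dv\T$ is $(c_0-c')z^{-2}\dv T+o(z^{-2})$. Therefore $c'=c_0$, which proves \eqref{exp3}.

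Now let $v$ be tangent to the sheet. The left-hand side of \eqref{deriv} is then $O(z^{-2})$. For the tensor $D$ given by \eqref{Ykv},
$$D_{ijl}\nu_iT_{jl}=-4T(v,B\nu),\qquad D_{jli}\nu_iT_{jl}=-8T(v,B\nu).$$
Hence $\beta_1=-2\beta_2$. For $v=\nu$, the left-hand side of \eqref{deriv} is $-2c_0z^{-3}\langle T,B\rangle+O(z^{-2})$. So $c_1=-\beta_2$ is not zero.
\end{proof}

\section{The conformal Willmore functional on small Hopf tori in $(M,g)$}\label{s:M}

Let $p$ be admissible. Near $p$ we replace $g$ by $\hat g$, and we choose the orientation so that $r(p)\le1/2$. In formulas, $r$ and $\lambda_j$ now denote the values at $p$. Let $\zeta_*=(E_1,E_2,E_3)$ be a positive eigenframe at $p$. Define $\theta_*\in(0,\pi/4]$ and $a_*\in(0,1)$ by
$$\sin^2\theta_*=r,\qquad (1+a_*^2)^2=\frac1{1-r}.$$

\subsection{The choice of the tori}

Suppose that an ascending and a descending arc of $\gamma$ cross. At the crossing they have the same value of $\kappa$, and their angles with the east direction are $\pm\theta$. At a point above the crossing, use the positive frame $(e_1,e_2,e_3)=(\text{east},f,\text{north})$. By \eqref{Thopf}, the two sheets have
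$$\tau_\pm=\cos\theta\,e_1\pm\sin\theta\,e_3,\qquad \nu_\pm=\mp\sin\theta\,e_1+\cos\theta\,e_3,\qquad T_\pm=e_2^2-\tau_\pm^2-\kappa\,e_2\odot\tau_\pm.$$
We take these formulas as definitions for all $(\theta,\kappa)$ near $(\theta_*,0)$. Put $S=T_++T_-$ and $\tilde S=T_+-T_-$. Then
$$S=2\begin{pmatrix}-\cos^2\theta&-\kappa\cos\theta&0\\-\kappa\cos\theta&1&0\\0&0&-\sin^2\theta\end{pmatrix},\qquad \tilde S=-2\sin\theta\,(\cos\theta\,e_1+\kappa\,e_2)\odot e_3.$$
On the frame bundle of $M$ consider the functions
$$m(\zeta)=\langle Y_\zeta,S\rangle,\qquad \tilde m(\zeta)=\langle Y_\zeta,\tilde S\rangle.$$
Let $\bar\zeta=\bar\zeta(\theta,\kappa)$ be the frame obtained from $\zeta_*$ by the small rotation about $E_3$ for which $\bar Y=Y_{\bar\zeta}$ commutes with $S$. Since the eigenvalues of $Y$ are critical at $p$,
\begin{equation}\label{crit}
dm(\bar\zeta)=0,\qquad\tilde m(\bar\zeta)=0.
\end{equation}
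Diagonalizing $S$, we find
\begin{align}
\bar Y_{12}&=-\frac{(\lambda_2-\lambda_1)\cos\theta}{1+\cos^2\theta}\,\kappa+O(\kappa^3),\label{Y12}\\
\bar m(\theta,\kappa):=m(\bar\zeta)&=2(\lambda_3-\lambda_1)\Big(r-\sin^2\theta+\frac{r\cos^2\theta}{1+\cos^2\theta}\,\kappa^2\Big)+O(\kappa^4).\notag
\end{align}
So $\mathcal Z=\{\bar m=0\}$ is an analytic curve through $(\theta_*,0)$, parametrized by $\kappa$. By \eqref{atheta}, along $\mathcal Z$
\begin{equation}\label{aZ}
(1+a^2)^2=\frac1{1-r}\Big(1+\Big(2-4r+\frac r{2-r}\Big)\kappa^2\Big)+O(\kappa^4),
\end{equation}
and the coefficient of $\kappa^2$ is positive. Two more coefficients will appear in the reduced functional:
\begin{align*}
\bb&=\frac{c_1}{\cos^3\theta}\sum_\pm\mathcal B(D_{\bar\zeta},\nu_\pm,T_\pm),\\
\cc&=\frac{8c_0}{\cos^2\theta}\Big(\kappa\sin^2\theta\cos\theta\,(\bar Y_{11}-\bar Y_{33})-\big((1+\kappa^2)\cos^2\theta-\kappa^2\sin^2\theta\big)\bar Y_{12}\Big).
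\end{align*}

\begin{lem}\label{algebra}
On one of the two halves $\{\pm\kappa>0\}$ of $\mathcal Z$, for small $|\kappa|$, we have $\bb\cc>0$ and the quadratic form
\begin{equation}\label{form}
(\xi,\eta)\mapsto\tfrac12\,d^2m(\bar\zeta)(\xi,\xi)+2\eta\tan\theta\;d\tilde m(\bar\zeta)\,\xi
\end{equation}
is nondegenerate on $\R^6\times\R$.
\end{lem}

\begin{proof}
At $\kappa=0$ we have \eqref{Dvanish}, and $\dv Y=0$ gives $D_{113}=-D_{223}$. Therefore
$$\sum_\pm D_{ijl}\nu_iT_{jl}=4\sin^2\theta\cos\theta\,D_{113},\qquad\sum_\pm D_{jli}\nu_iT_{jl}=-4\cos^3\theta\,D_{113}.$$
So $\bb(\theta_*,0)=-4c_1\frac{1+r}{1-r}D_{223}$, which is not zero by (iii). By \eqref{Y12}, along $\mathcal Z$
$$\cc=-\frac{8c_0(\lambda_3-\lambda_1)\,r}{(2-r)\cos\theta_*}\,\kappa+O(\kappa^2).$$
Hence $\bb\cc>0$ on one half of $\mathcal Z$.

It suffices to prove nondegeneracy at $(\theta_*,0)$. Write a frame as a rotation of the eigenframe at a point $p'$. The diagonal matrix $Y_*$ of the eigenvalues has norm one, so it depends on $p'$ only through $r(p')$. Since $dr(p)=0$, the form \eqref{form} splits into a block in $p'$ and a block in the rotation and $\eta$.

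The first block is $\frac12\langle\partial_rY_*,S\rangle\,\mathrm{Hess}\,r$. The matrices $\partial_rY_*$ and $S$ are non-zero, diagonal, trace-free and orthogonal to $Y_*$. So they are proportional, and this block is nondegenerate by (ii).

An infinitesimal rotation changes $Y_*$ by a symmetric matrix $B$ with zero diagonal, and $B$ determines the rotation. An element of the kernel of the second block satisfies
$$[B,S]+2\eta\tan\theta\,[Y_*,\tilde S]=0,\qquad\langle B,\tilde S\rangle=0.$$
The second equation gives $B_{13}=0$. The entry $13$ of the first then gives $\eta=0$. Since $S_{22}$ differs from $S_{11}$ and $S_{33}$, also $B_{12}=B_{23}=0$.
\end{proof}

\begin{lem}\label{arith}
There are a point $(\theta_1,\kappa_1)\in\mathcal Z$ as in Lemma \ref{algebra} and, for infinitely many primes $N$, Hopf tori $\Sigma_N$ with $N$ cells, such that the following hold.
\begin{itemize}
\item[(a)] Proposition \ref{linear}(b) applies to $\Sigma_N$, with constants independent of $N$.
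\item[(b)] $\Sigma_N$ has a crossing with data $(\theta_N,\kappa_N)\to(\theta_1,\kappa_1)$.
\item[(c)] $|\bar m(\theta_N,\kappa_N)|\asymp N^{-3/2}$, and $c_0\,\bar m(\theta_N,\kappa_N)$ and $\cc(\theta_1,\kappa_1)$ have opposite signs.
\end{itemize}
\end{lem}

\begin{proof}
The data $(\theta,\kappa)$ determine $a$ and a point on an ascending arc of $\gamma$. Let $\pi\psi$ be the difference in longitude between this point and the next northernmost point. The following descending arc reaches the same latitude after a difference in longitude of $2\pi\psi$. So $(\theta,\kappa)$ are the data of a crossing on a torus with $N$ cells as soon as
$$\omega=n/N\ \text{ in lowest terms},\qquad N\psi\in\Z.$$

The function $\psi$ is analytic in $(a,\kappa)$, and $\partial_\kappa\psi\neq0$. By \eqref{aZ}, along $\mathcal Z$ we have $d\psi/d\kappa\ne0$ and $d\omega/d\kappa=0$ at $\kappa=0$, while $a\in\mathcal A$ for small $\kappa\neq0$. So the half of $\mathcal Z$ chosen in Lemma \ref{algebra} is a graph $\psi=\Xi(\omega)$, with $|\Xi'|\to\infty$ as $\kappa\to0$. By analyticity, $\Xi''\ne0$ for small $|\kappa|$. Choose $(\theta_1,\kappa_1)$, with corresponding value $\omega_1$, so that $K=\Xi'(\omega_1)$ is an integer. Near this point $(\omega,\psi)$ are coordinates, and $\bar m$ is a nowhere vanishing multiple of $\psi-\Xi(\omega)$.

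The function $\Xi_1=\Xi-K\omega$ has a nondegenerate critical point at $\omega_1$. Given a large prime $N$, choose an integer $n'$ such that $n'/N-\Xi_1(\omega_1)$ has the sign of $\Xi_1''(\omega_1)$ and modulus between $1/N$ and $2/N$. Let $\omega_N>\omega_1$ be the nearby solution of $\Xi_1(\omega_N)=n'/N$. Then $\omega_N-\omega_1\asymp|\Xi_1'(\omega_N)|\asymp N^{-1/2}$. For integers $n$ with $1\le|n-N\omega_N|\le2J+2$, the point
$$(\omega,\psi)=\Big(\frac nN,\frac{n'+Kn}N\Big)$$
satisfies $|\psi-\Xi(\omega)|=|n'/N-\Xi_1(n/N)|\asymp N^{-3/2}$. The sign of $\psi-\Xi(\omega)$ is opposite on the two sides of $\omega_N$. The fraction $n/N$ is in lowest terms, because $N$ is prime and $\omega_1\notin\Z$. So there are $2J+1$ consecutive integers $n$ for which (b) and (c) hold.

It remains to show that, for small $\delta_0$, each $\vartheta=\vartheta_l$ violates \eqref{gap} for at most two of these integers. There are three cases.

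Suppose that $\vartheta''\neq0$ and that $n_1<n_2<n_3$ violate \eqref{gap}. Put $y_i=N\vartheta(n_i/N)$. The number
$$(n_3-n_2)y_1-(n_3-n_1)y_2+(n_2-n_1)y_3$$
is within $4J\delta_0/N$ of an integer. By Taylor's formula its modulus is $\asymp1/N$. This is impossible for small $\delta_0$ and large $N$.

If $\vartheta=\alpha\omega+\beta$ with $\alpha$ irrational, then for large $N$ at most one of the integers violates \eqref{gap}.

Finally, let $\alpha$ be rational with denominator $d$, and let $\beta$ be irrational. For small $\delta_0$, a violation gives $\dist(Nd\beta,\Z)<1/(2N)$. By Legendre's theorem, the large prime $N$ is then the denominator of a convergent of $d\beta$. These denominators grow exponentially, so infinitely many primes remain after we discard them.
\end{proof}

From now on $\Sigma=\Sigma_N$. The objects $\theta,\kappa,T_\pm,m,\tilde m,\bar\zeta,\bar m$ refer to the crossing of Lemma \ref{arith}, while $\bb$ and $\cc$ denote the values at $(\theta_1,\kappa_1)$. We put
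$$\e=|\bar m|\asymp N^{-3/2},\qquad\delta_N=N^{-7/8},\qquad\ee=\frac{c_0\,\mathrm{sign}(\bar m)}{\cos^2\theta_1}.$$
The sign of $\ee$ is opposite to the common sign of $\bb$ and $\cc$. Note that
\begin{equation}\label{scales}
\e+N^{-1}=o(\delta_N),\qquad\delta_N^2=o(\e).
\end{equation}

\subsection{The finite dimensional reduction}

Fix a point $x_*$ above the crossing. After an isometry preserving $f$, the point $x_*$ and the frame $(e_1,e_2,e_3)$ at it do not depend on $N$. Put
$$q=\exp_{x_*}\big(\sigma(e_3+\eta e_1)\big),$$
and identify $T_qS^3$ with $\R^3$ by the frame $(\text{east},f,\text{north})$ at $q$. We use fixed local coordinates on the frame bundle of $M$. The nine parameters $w=(\zeta,\eta,\sigma,\rho)$ range in the set
$$Z_N=\big\{|\zeta-\bar\zeta|^2+\eta^2\le\delta_N^2,\ \ (\sigma/\e,\rho/\e^2)\in\Omega\big\},$$
where $\Omega\subset(0,\infty)^2$ is a closed disc to be fixed in Subsection \ref{ss:proof}. The symbol $\partial$ stands for any of the nine derivatives $\partial_\zeta$, $\partial_\eta$, $\sigma\partial_\sigma$, $\rho\partial_\rho$.

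The curve $\gamma$ consists of the images of the two crossing arcs under the rotations by $2\pi i/N$, $|i|<N/2$. Each arc meets the parallel of $\pi(x_*)$ once, transversally. So the distance from $\pi(q)$ to the $i$-th rotated arc is $\asymp\e$ for $i=0$, and $\asymp|i|/N$ otherwise. Let $d$ be the distance from $q$, and let $d_i$ be its minimum on $Q_i$. Then
\begin{equation}\label{sums}
d_i\ge C^{-1}\e,\qquad\sum_id_i^{-\beta}\le C\e^{-\beta}\ \ (\beta>1),\qquad\|d^{-\beta}\|_{L^\alpha(Q_i)}\le Cd_i^{2/\alpha-\beta}\ \ (\alpha\beta>2).
\end{equation}

We transplant $\Sigma$ into $M$ by the map $\Psi_w=\phi_\zeta(\rho\,\Pi_q)$. By Lemma \ref{charts}, $\Psi_w^*g$ is conformal to $g_0+h_w$, where $h_w=(k_\zeta(\rho\,\cdot))^q$. On $\{d\ge C^{-1}\e\}$ we have
\begin{equation}\label{hbound}
|\nabla^jh_w|+|\nabla^j\partial h_w|\le C_j\,\e^6d^{-3-j}.
\end{equation}
Let $E(u,h)$ be the energy of the normal graph of $u$ over $\Sigma$, computed in the metric $g_0+h$. A prime denotes the derivative in $u$.

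Fix nine conformal Killing fields which are independent modulo $f$. Their normal components $\varphi_1,\dots,\varphi_9$ form a basis of $\mathcal K$, and they are bounded with all derivatives. Choose a strip of $\Sigma_N$ at a fixed distance from $x_*$, in such a way that these strips converge as $N\to\infty$. By Lemma \ref{nine} there are smooth functions $\chi_i$ supported in the strip, convergent as $N\to\infty$, with $\int\chi_i\varphi_j=\delta_{ij}$.

\begin{lem}\label{aux}
For large $N$ and $w\in Z_N$ there is a smooth function $u_w$, continuous in $w$ with respect to $\|\cdot\|_+$, such that
$$E'(u_w,h_w)\in\mathrm{span}(\chi_1,\dots,\chi_9),\qquad\|u_w\|_+\le CN\e^{2.9}.$$
Moreover, put $F_\partial(w)=\partial_hE(u_w,h_w)[\partial h_w]$ and $\Phi(w)=G_q(k_\zeta(\rho\,\cdot))$. Then, uniformly on $Z_N$,
\begin{equation}\label{force}
F_\partial=\partial\Phi+o(\e^5).
\end{equation}
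\end{lem}

\begin{proof}
In Fermi coordinates along $\Sigma$, the integrand of $E$ is a quadratic polynomial in $(\nabla^2u,\nabla h)$. Its coefficients are smooth functions of $(x,u,\nabla u,h)$, and $h,\nabla h$ are evaluated at $(x,u(x))$. On each cell, Sobolev's inequality gives
$$\|v\|_{C^1}\le C\|v\|_+,\qquad\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^{20}}\le C\|\varphi\|_-.$$
Let $\|u\|_+\le\e^2$. Using H\"older's inequality on each cell and summing over the cells, we obtain
\begin{equation}\label{est0}
\|(E''(u,0)-L)v\|_*\le CN\e^2\|v\|_+.
\end{equation}

Put $W(u)=E(u,h_w)-E(u,0)$, $U=|\nabla^2u|$ and $[\varphi]=|\varphi|/d+|\nabla\varphi|$. By \eqref{hbound}, the integrands of $W'(u)\varphi$ and $W''(u)(v,\varphi)$ are bounded by $C\e^6d^{-4}$ times, respectively,
\begin{gather*}
(1+U+dU^2)[\varphi]+(1+dU)|\nabla^2\varphi|,\\
(1+U+dU^2)[v][\varphi]+(1+dU)\big([v]|\nabla^2\varphi|+[\varphi]|\nabla^2v|\big)+d\,|\nabla^2v||\nabla^2\varphi|.
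\end{gather*}
Apply H\"older's inequality and \eqref{sums} on $Q_i$, noting that $\|u\|_+\le Cd_i^2$. The two integrals are at most $C\e^6d_i^{-3.1}\|\varphi\|_-$ and $C\e^6d_i^{-4.1}\|v\|_+\|\varphi\|_-$. The largest contributions come from $d^{-4}|\nabla^2\varphi|$ and $d^{-5}|v||\nabla^2\varphi|$. Summing over $i$ gives
\begin{equation}\label{est1}
\|W'(u)\|_*\le C\e^{2.9},\qquad\|W''(u)v\|_*\le C\e^{1.9}\|v\|_+.
\end{equation}

For a functional $\Lambda$, let $\mathcal G\Lambda$ be the solution of $Lu=\Lambda-\sum_i\Lambda(\varphi_i)\chi_i$ with $\int u\chi_i=0$ for all $i$. By Proposition \ref{linear}, $\|\mathcal G\Lambda\|_+\le CN\|\Lambda\|_*$. Consider the map
$$u\mapsto-\mathcal G\big(E'(u,h_w)-Lu\big)$$
on the ball $\|u\|_+\le\e^2$, and recall that $N\asymp\e^{-2/3}$. By \eqref{est0} and \eqref{est1}, its Lipschitz constant is at most $CN(N\e^2+\e^{1.9})=o(1)$. Since $E'(0,0)=0$, its value at $0$ has norm at most $CN\e^{2.9}=o(\e^2)$. So it has a unique fixed point $u_w$, which depends continuously on $w$ and satisfies the stated bound.

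The function $u_w$ is of class $C^{1,1/10}$. It solves a fourth order elliptic equation in divergence form, whose leading coefficients are smooth functions of $(x,u,\nabla u)$ and whose lower order terms grow at most quadratically in $\nabla^2u$. The $L^p$ estimates improve the integrability exponent of $\nabla^2u_w$ successively from $20/9$ to $5/2$, $10/3$ and $10$. Schauder theory then shows that $u_w$ is smooth.

Finally, $\partial\Phi=\partial_hE(0,0)[\partial h_w]$. By \eqref{hbound}, the first estimate in \eqref{est1} also holds for the functional $u\mapsto\partial_hE(u,h_w)[\partial h_w]$ in place of $W$. Hence
$$|F_\partial-\partial\Phi|\le C\e^{2.9}\|u_w\|_++C\e^{12}\int_\Sigma d^{-8}\le C(N\e^{5.8}+\e^6)=o(\e^5).\qedhere$$
\end{proof}

\begin{lem}\label{constraint}
Let $N$ be large. If all nine functions $F_\partial$ vanish at $w\in Z_N$, then the image under $\Psi_w$ of the graph of $u_w$ is a conformal Willmore torus in $(M,g)$.
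\end{lem}

\begin{proof}
Write $E'(u_w,h_w)=\sum_it_i\chi_i$. Keep $u=u_w$ fixed and vary $w'$. By conformal invariance, $E(u,h_{w'})$ is the energy, in the metric $g_0+h_w$, of the image of the graph under $\Psi_w^{-1}\Psi_{w'}$. Therefore $F_\partial(w)$ is the first variation of the energy of the graph along the vector field $X_\partial=(d\Psi_w)^{-1}\partial\Psi_w$. Thus
$$\sum_it_i\int\chi_i\,v_X=0$$
for every linear combination $X$ of the fields $X_\partial$, where $v_X$ is the variation of the graph function induced by $X$.

Consider these fields near the supports of the $\chi_i$, in the chart $\Pi_q$. The rotations of the frame $\zeta$ give the rotation fields, and $\rho\partial_\rho$ gives the dilation field. The motions of the base point of $\zeta$, multiplied by $\rho$, give the translation fields up to $O(\rho)$. These seven fields converge to a basis of the conformal Killing fields that vanish at $x_*$. The derivatives $\partial_\sigma$ and $\sigma^{-1}\partial_\eta$ give in the limit two Killing fields whose values at $x_*$ span the horizontal plane. So the nine limit fields are independent modulo $f$. Since $u_w\to0$ in $C^1$, the corresponding matrix $(\int\chi_iv_X)$ converges to an invertible one. Hence all $t_i$ vanish.
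\end{proof}

\subsection{Expansion of the reduced functional}

Introduce the rescaled variables
$$\hat\zeta=\frac{\zeta-\bar\zeta}{\delta_N},\qquad\hat\eta=\frac\eta{\delta_N},\qquad\hat\sigma=\frac\sigma\e,\qquad\hat\rho=\frac\rho{\e^2}.$$
Let $\mathcal Q$ be the nondegenerate form \eqref{form} at $(\theta_1,\kappa_1)$, and put
$$\Phi_0(\hat\sigma,\hat\rho)=\ee\,\frac{\hat\rho^3}{\hat\sigma^2}+\cc\,\frac{\hat\rho^3}{\hat\sigma}+\bb\,\frac{\hat\rho^4}{\hat\sigma^3}.$$

\begin{pro}\label{expansion}
Uniformly on $Z_N$, as $N\to\infty$,
\begin{align*}
(\partial_\zeta\Phi,\partial_\eta\Phi)&=\frac{c_0\rho^3\delta_N}{\sigma^2\cos^2\theta}\,\big(\nabla\mathcal Q(\hat\zeta,\hat\eta)+o(1)\big),\\
(\sigma\partial_\sigma\Phi,\rho\partial_\rho\Phi)&=\e^5\big((\hat\sigma\partial_{\hat\sigma}\Phi_0,\hat\rho\partial_{\hat\rho}\Phi_0)+o(1)\big).
\end{align*}
\end{pro}

\begin{proof}
The estimates in Step 1 also hold after applying any of the derivatives $\partial$.

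\emph{Step 1: reduction to the two crossing sheets.} By Lemma \ref{charts}, \eqref{firstvar} and \eqref{sums},
$$\Phi=\rho^3\langle\T(q),Y_\zeta\rangle+\rho^4G_q(k^{(4)}_\zeta)+O(\rho^5\e^{-4}),$$
and the remainder is $O(\e^6)$. We now apply Lemma \ref{sheets}. A sheet obtained from one of the two crossing sheets by the rotation $2\pi i/N$, $i\ne0$, has $z\asymp|i|/N$. Its tensor $T$, transported to $q$, equals $T_\pm+O(z)$. Together, these sheets contribute to $\T$ a combination of $T_+$ and $T_-$ with coefficients $O(N^2)$, plus a term $O(N\log N)$. Their contribution to \eqref{exp4} is $O(N^3)=o(\e^{-3})$.

The two crossing sheets have $z=\sigma(\cos\theta\mp\eta\sin\theta)+O(\sigma^2)$. Expanding their brackets in \eqref{exp3} in powers of $\sigma$, we obtain
\begin{equation}\label{Texp}
\T(q)=\frac{c_0}{\sigma^2}\sum_\pm\Big(\frac1{(\cos\theta\mp\eta\sin\theta)^2}+\alpha_\pm\Big)T_\pm+\frac{\T_1(\eta)}\sigma+o(\e^{-1}).
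\end{equation}
Here $\alpha_\pm(\eta,\sigma)=O(\e^2N^2)=O(1/N)$. The function $\T_1$ is smooth and converges as $N\to\infty$.

\emph{Step 2: $\langle\T_1(0),\bar Y\rangle\to\cc$.} Along a normal geodesic of the cylinder, the fields $f$ and $\tau=f\times\nu$ satisfy $\nabla_\nu f=\tau$ and $\nabla_\nu\tau=-f$. So the parallel transports of $f$ and $\tau$ are $f-z\tau$ and $\tau+zf$, up to $O(z^2)$. By \eqref{Thopf}, the bracket in \eqref{exp3} is therefore, up to a bounded term,
$$\frac{1+O(z)}{z^2}\Big(f^2-\tau^2-\big(\kappa+2z(1+\kappa^2)\big)f\odot\tau-z\kappa'\,f\odot\nu\Big),$$
where the factor $1+O(z)$ is a scalar. Corrections to scalar factors do not contribute in the limit, because $\langle T_\pm,\bar Y\rangle=\bar m/2\to0$.

For the ascending sheet, the pairing of $\bar Y$ with the tensor in parentheses is
$$\bar Y_{22}-\bar Y_{11}\cos^2\theta-\bar Y_{33}\sin^2\theta-2\bar Y_{12}\Big(\big(\kappa+2z(1+\kappa^2)\big)\cos\theta-z\kappa'\sin\theta\Big).$$
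In this formula $\kappa$ is taken at the nearest point, and $\theta$ is the angle between $\tau$ and the east direction at $q$. For $\eta=0$ the point $\pi(q)$ moves along a meridian, along which east and north are parallel. The nearest point moves along $\gamma$ with initial speed $\sin\theta$. Hence, at $\sigma=0$,
$$\partial_\sigma z=\cos\theta,\qquad\partial_\sigma\theta=2\kappa\sin\theta,\qquad\partial_\sigma\kappa=\kappa'\sin\theta.$$
The terms with $\kappa'$ cancel, and the $\sigma$-derivative of the pairing is
$$4\kappa\sin^2\theta\cos\theta\,(\bar Y_{11}-\bar Y_{33})-4\big((1+\kappa^2)\cos^2\theta-\kappa^2\sin^2\theta\big)\bar Y_{12}.$$
This is even in $\theta$, so the descending sheet gives the same value. Multiplying the sum by $c_0/\cos^2\theta$, we get $\cc$ in the limit.

\emph{Step 3: conclusion.} By \eqref{Texp}, Step 2 and \eqref{exp4},
$$\Phi=\frac{c_0\rho^3}{\sigma^2\cos^2\theta}\,\mathcal M+\cc\,\frac{\rho^3}\sigma+\bb\,\frac{\rho^4}{\sigma^3}+\mathcal E,$$
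where $\partial_\zeta\mathcal E,\partial_\eta\mathcal E=O(\e^5)$, $\ \sigma\partial_\sigma\mathcal E,\rho\partial_\rho\mathcal E=o(\e^5)$, and
$$\mathcal M=\sum_\pm\Big(\frac1{(1\mp\eta\tan\theta)^2}+\alpha_\pm\cos^2\theta\Big)\frac{m\pm\tilde m}2.$$
By \eqref{crit}, on $Z_N$ we have $m=\bar m+O(\delta_N^2)$ and $\tilde m=O(\delta_N)$. Using \eqref{scales} and Taylor's formula, we get
$$\mathcal M=\bar m+o(\e),\qquad\sigma\partial_\sigma\mathcal M=o(\e),\qquad(\partial_\zeta\mathcal M,\partial_\eta\mathcal M)=\delta_N\big(\nabla\mathcal Q(\hat\zeta,\hat\eta)+o(1)\big).$$
Since $\rho^3/\sigma^2\asymp\e^4$ and $\e=o(\delta_N)$, the proposition follows.
\end{proof}

\subsection{Proof of the existence Theorems}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{local}]
We have
$$\hat\sigma\partial_{\hat\sigma}\Phi_0=-\frac{\hat\rho^3}{\hat\sigma^2}\Big(2\ee+\cc\hat\sigma+3\bb\frac{\hat\rho}{\hat\sigma}\Big),\qquad\hat\rho\partial_{\hat\rho}\Phi_0=\frac{\hat\rho^3}{\hat\sigma^2}\Big(3\ee+3\cc\hat\sigma+4\bb\frac{\hat\rho}{\hat\sigma}\Big).$$
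The two expressions in parentheses are affine in $(\hat\sigma,\hat\rho/\hat\sigma)$, with determinant $-5\bb\cc\neq0$. They vanish exactly when
$$\hat\sigma=-\frac{\ee}{5\cc},\qquad\frac{\hat\rho}{\hat\sigma}=-\frac{3\ee}{5\bb}.$$
Both numbers are positive by our choice of signs. So $\Phi_0$ has a unique critical point in $(0,\infty)^2$, and it is nondegenerate. Let $\Omega$ be a small closed disc centred there.

In the rescaled variables, $Z_N$ is the product of the closed unit ball of $\R^7$ with $\Omega$. By \eqref{force} and Proposition \ref{expansion}, the continuous maps
$$\Big(\frac{\sigma^2\cos^2\theta}{c_0\rho^3\delta_N}\,(F_{\partial_\zeta},F_{\partial_\eta}),\ \e^{-5}(F_{\sigma\partial_\sigma},F_{\rho\partial_\rho})\Big)$$
converge uniformly on this set to $(\nabla\mathcal Q,\hat\sigma\partial_{\hat\sigma}\Phi_0,\hat\rho\partial_{\hat\rho}\Phi_0)$. The limit map has exactly one zero, which is interior and nondegenerate. By the Brouwer degree, for large $N$ all $F_\partial$ vanish at some $w\in Z_N$. Lemma \ref{constraint} then gives a smooth immersed conformal Willmore torus.

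This torus lies within distance $C\rho/\e\le C\e$ of the base point of $\zeta$, and that point is within distance $C\delta_N$ of $p$. Its energy is
$$E(u_w,h_w)=2\pi N\int_0^\ell(1+\kappa^2)\,ds+o(N)\asymp N.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{generic}, an open and dense set of metrics has an admissible point. For each such metric, Theorem \ref{local} gives conformal Willmore tori whose diameters are positive and tend to zero. Infinitely many of them have pairwise distinct images.
\end{proof}

\end{document}
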